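# Sharp decay and modified scattering for the one-dimensional defocusing NLS with Gaussian or large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Gaussian measure on data of infinite mass, Burq and Thomann proved almost sure scattering for the one-dimensional defocusing NLS of degree $p>3$, and $L^{p+1}$ decay with a logarithmic loss for $1<p<5$. We remove the logarithm for all these $p$ and prove the matching lower bound. In the whole long-range regime $1<p\le3$ we prove strong convergence of the rescaled amplitude. We prove almost sure modified scattering for the cubic equation and for an interval of subcubic powers. The same proof gives modified scattering for every datum in $\Sigma$, of any size, when $8/3<p\le3$. Integrability is not used.

## 1. Introduction

We study
$$i\partial_sU+\partial_y^2U=|U|^{p-1}U,\qquad U(0)=U_0,\qquad (s,y)\in\mathbb R^2. \tag{1.1}$$
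Let $H=-\partial_x^2+x^2$, with normalised eigenfunctions $e_n$. Let $\Sigma$ be the space with norm $\|h\|_\Sigma^2=\|h'\|_2^2+\|xh\|_2^2$. Let $\mu$ be the law of
$$\sum_{n\ge0}(2n+1)^{-1/2}\,\mathsf g_ne_n ,$$
where the $\mathsf g_n$ are independent with density $\pi^{-1}e^{-|z|^2}$ on $\mathbb C$. Almost every sample lies in $L^{p+1}\setminus L^2$.

### Known results

**Random data.** Burq and Thomann [BT, Theorem 1.2], extending [BTT], proved the following for $\mu$-almost every $U_0$. The solution is global, it scatters if $p>3$, and for $1<p<5$
$$\|U(s)\|_{p+1}\le C\,(1+\log\langle s\rangle)^{\frac1{p+1}}\langle s\rangle^{-(\frac12-\frac1{p+1})}.$$
For $p\ge5$ there is no logarithm. They remark that it could be removed for some $p$ close to $5$, and leave the general case open. The related almost sure results [La, SW1, BKVT] also concern short-range nonlinearities.

**The cubic equation.** Modified scattering was proved by Hayashi and Naumkin [HN] for small weighted data, and by Deift and Zhou [DZ] for all data in $\Sigma$ by inverse scattering. Georgiev and Ozawa [GO] have a large-data result that is conditional on $L^\infty$ decay. Chen [Ch] proved by inverse scattering that the rescaled amplitude converges for every $L^2$ datum, and constructed a generalised phase. He also showed that modified scattering to a fixed Fourier profile fails for some $L^2$ data. None of these results applies to samples of $\mu$.

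**Subcubic powers.** For $2<p<3$, Hayashi, Kaikina and Naumkin proved modified scattering for small, analytic, nowhere vanishing data; see the survey in [KM, §1]. For general data in $\Sigma$, Carles, Carrapatoso and Hillairet [CCH] proved weak convergence of the rescaled density. The recent papers of Kawamoto and Mizutani [KM] and of Shen and Wu [SW2] treat the final-state problem: they construct solutions with prescribed asymptotics.

### New results

For $s\ge1$ put
$$\mathcal U(s,x)=(2s)^{1/2}e^{-isx^2}U(s,2sx),\qquad \Phi(s)=\int_1^s(2r)^{-\frac{p-1}2}\,dr .$$
Thus $\Phi(s)=\frac12\log s$ when $p=3$.

**Theorem 1.** *For $\mu$-almost every $U_0$, the solution of (1.1) constructed in [BT] has the following properties.*

1. *If $1<p<5$, there are $c,C>0$, depending on $U_0$, such that for all $s\in\mathbb R$*
$$c\,\langle s\rangle^{-(\frac12-\frac1{p+1})}\le\|U(s)\|_{p+1}\le C\,\langle s\rangle^{-(\frac12-\frac1{p+1})}.$$
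2. *If $1<p\le3$, there is a nonnegative $\alpha\in L^{p+1}\setminus L^2$ such that $|\mathcal U(s)|\to\alpha$ in $L^{p+1}$ as $s\to+\infty$. Moreover, for some $c_p>0$ depending only on $p$,*
$$(2s)^{\frac12-\frac1{p+1}}\|U(s)\|_{p+1}=\|\alpha\|_{p+1}+O(s^{-c_p}).$$
3. *If $2.99\le p\le3$, there is $\beta$ with $|\beta|=\alpha$ such that*
$$\big\|\,\mathcal U(s)-\beta\,e^{-i\Phi(s)|\beta|^{p-1}}\big\|_{p+1}\longrightarrow0\qquad(s\to+\infty).$$

**Theorem 2.** *Let $U_0\in\Sigma$ and $1<p\le3$. Then $|\mathcal U(s)|$ converges in $L^2\cap L^{p+1}$ to some $\alpha$. If $8/3<p\le3$, there is $\beta$ with $|\beta|=\alpha$ such that*
$$\mathcal U(s)-\beta\,e^{-i\Phi(s)|\beta|^{p-1}}\longrightarrow0\quad\text{in }L^2\cap L^{p+1}.$$

Negative times follow by complex conjugation, which preserves $\mu$.

Part 1 of Theorem 1 answers the question in [BT], and parts 2 and 3 go past their threshold $p>3$. To my knowledge Theorem 2 is new for every $p<3$. I do not expect the thresholds $2.99$ and $8/3$ to be optimal. Below them, only the amplitude is determined here.

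### Method

The pseudo-conformal energy of a sample of $\mu$ is infinite, but its increments are finite. Section 3 shows that these increments control the distance of the solution from a fixed set of typical Gaussian fields. It uses the change of variables of [BT] in the form of Jarzynski's identity [Ja], together with Gaussian isoperimetry.

Sections 4–6 improve the pseudo-conformal estimate by a power of time. We subtract from the potential energy its Moreau–Yosida regularisation in the Wasserstein metric [JKO, AGS], and use the optimal displacement as a virial multiplier. The computation is related to displacement convexity [Mc] and to the one-dimensional interaction Morawetz identity [PV]. The Lyapunov functional is inspired by those for convex dynamics with vanishing damping [SBC].

## 2. Preliminaries

Let $1<p<5$ and set
$$\gamma=\tfrac{p+1}2,\quad \gamma'=\tfrac{\gamma}{\gamma-1},\quad a=3-\gamma=\tfrac{5-p}2,\quad T=\tfrac\pi4,\quad \tau=T-t,\quad F(u)=|u|^{p-1}u .$$
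With $s=\frac12\tan2t$, the lens transform $u(t,x)=(\cos2t)^{-1/2}e^{-isx^2}U(s,x/\cos2t)$ solves
$$iu_t=Hu+gF(u),\qquad u(0)=U_0,\qquad g(t)=(\cos2t)^{-a}\sim\tau^{-a},\qquad 0\le t<T. \tag{2.1}$$
Moreover $\|U(s)\|_{p+1}=(\cos 2t)^{\frac12-\frac1{p+1}}\|u(t)\|_{p+1}$. Write
$$V(t)=\frac1\gamma\int|u(t)|^{2\gamma}.$$
We treat two cases together.

**(D)** $U_0\in\Sigma$. Then $u\in C([0,T);\Sigma)$ and the mass is conserved. Put $K(t)=\|u(t)\|_\Sigma^2$. The pseudo-conformal law reads $(K+gV)'=g'V$; see [Ca, Chapter 7].

**(R)** $U_0$ has law $\mu$. By [BT, Proposition 9.3], almost surely (2.1) has a Duhamel solution with $u-e^{-itH}U_0\in C([0,T);\operatorname{Dom}H^{\lambda/2})$ for some $\lambda>\frac12-\frac1{p+1}$. By Sobolev embedding and (G1) below, $u\in C([0,T);L^{p+1})$. In this case we *define*
$$K(t)=V(0)-g(t)V(t)+\int_0^tg'V. \tag{2.2}$$

In both cases, with $k=K/g$,
$$(k+V)'=-\frac{g'}g\,k. \tag{2.3}$$
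In case (D) we have $k\geq0$, so $k$ and $V$ are bounded.

We use four standard facts.

* By Mehler's formula, $\|e^{-itH}f\|_{p+1}\lesssim|t|^{-1/2}\|f\|_{(p+1)/p}$ for $|t|\le T$.
* $\|e_n\|_\infty\lesssim(1+n)^{-1/12}$.
* Let $\chi\in C_c^\infty(-1,1)$ be real and equal to $1$ on $[-\frac12,\frac12]$. The operators $S_L=\chi(H/L)$ are uniformly bounded on $L^r$ [BTT, Proposition 4.1]. Hence they converge strongly to the identity for $1<r<\infty$.
* The Cameron–Martin norm of $\mu$ is $\sqrt2\|\cdot\|_\Sigma$. So Borell's inequality [Bo] says that if $\mu(\mathcal C)\ge\frac12$, then $\mu(\mathcal C+\{\|h\|_\Sigma\le r\})\ge1-e^{-r^2}$.

The numbers $N,X\ge1$ are always dyadic. Let $J_N$ be convolution with $N\varphi(N\cdot)$, where $\varphi$ is a smooth even probability density supported in $[-1,1]$. Let $\zeta_X=\zeta(\cdot/X)$, where $0\le\zeta\le1$ is smooth, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Constants in pathwise estimates may depend on the solution. The notation $O(\tau^\infty)$ means $O(\tau^L)$ for every $L$.

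## 3. The renormalised energy

Put $\chi_X=(\zeta_X^2)'$ and $Q_{N,X}(z)=\operatorname{Im}\int\chi_X\overline{J_Nz}\,(J_Nz)'$.

**Lemma 3.** *There are $c>0$ and a compact set $\mathcal C\subset L^{p+1}$ with $\mu(\mathcal C)\ge\frac12$ such that the following bounds hold uniformly on $\mathcal C$. They also hold for $\mu$-almost every $z$, with constants depending on $z$.*

* **(G1)** *The map $t\mapsto e^{-itH}z$ is bounded in $C^c(\mathbb R;L^{p+1})$.*
* **(G2)** *For every small $\epsilon>0$,*
$$\|z\|_{C^{1/2-\epsilon}[-X,X]}+\int_{|x|\le X}|z|^2+X^{\gamma-1}\int_{|x|\ge X}|z|^{2\gamma}\le C_\epsilon X^\epsilon.$$
* **(G3)** $|Q_{N,X}(z)|\le CX^{-1/4}$.

*Proof.* By interpolation, $\|e_n\|_{p+1}$ decays like a power of $n$. By Minkowski's inequality, for $m\ge p+1$,
$$\Big(\mathbb E\Big\|\sum c_n\mathsf g_ne_n\Big\|_{p+1}^m\Big)^{1/m}\lesssim_m\Big(\sum|c_n|^2\|e_n\|_{p+1}^2\Big)^{1/2}.$$
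For $e^{-itH}z-e^{-it'H}z$ the right side is bounded by a positive power of $|t-t'|$. Kolmogorov's criterion gives (G1).

For $h\in\Sigma$ we have $|h(x)|^2\lesssim\langle x\rangle^{-1}\|h\|_\Sigma^2$ and $|h(x)-h(y)|^2\le|x-y|\|h\|_\Sigma^2$. By duality,
$$\mathbb E|z(x)|^2\lesssim\langle x\rangle^{-1},\qquad\mathbb E|z(x)-z(y)|^2\le|x-y|.$$
By Kolmogorov's criterion, every moment of the $C^{1/2-\epsilon}$ norm is bounded uniformly over intervals of length $2$. The two integrals in (G2) have means $O(\log 2X)$ and $O(X^{1-\gamma})$. The Borel–Cantelli lemma gives (G2).

Integration by parts gives $Q_{2N,X}-Q_{N,X}=\operatorname{Im}\sum \mathsf S_{mn}\bar{\mathsf g}_m\mathsf g_n$, where $\mathsf S$ is the real matrix of
$$H^{-1/2}(J_{2N}-J_N)\big(\chi_X\partial(J_{2N}+J_N)+\chi_X'J_N\big)H^{-1/2}.$$
The symbol of $(1-\partial^2)^{-1/2}(J_{2N}-J_N)$ has $L^2$ norm $O(N^{-1/2})$, and $\|\chi_X\|_{H^1}\lesssim X^{-1/2}$. Hence $\|\mathsf S\|_{HS}\lesssim(NX)^{-1/2}$. The diagonal terms of the sum are real, so
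$$\|Q_{2N,X}-Q_{N,X}\|_{L^2(\mu)}\lesssim(NX)^{-1/2}.$$
In the same way $\|Q_{1,X}\|_{L^2(\mu)}\lesssim X^{-1/2}$. Thus $\mathbb E\sum_XX^{1/4}\sup_N|Q_{N,X}|<\infty$, which gives (G3).

Only countably many random constants are needed. Bound them all on a set of measure greater than $\frac12$, and use inner regularity to obtain $\mathcal C$. ∎

**Proposition 4.** *In case (R), almost surely $V$ is bounded and $k$ is bounded above on $[0,T)$. Moreover, for every small $\epsilon>0$ and every $t$ close to $T$,*
$$u(t)=z+h+O_{L^{p+1}}(\tau^\infty),\qquad z\in\mathcal C,\qquad\|h\|_\Sigma^2\le(1+\epsilon)K(t)+C_\epsilon\tau^{-\epsilon}. \tag{3.1}$$

*Proof.* **Step 1: change of variables.** Let $u_L$ solve
$$i\partial_tu_L=Hu_L+gS_LF(S_Lu_L),\qquad u_L(0)=U_0.$$
The modes with $2n+1>L$ rotate linearly, which preserves their law. The remaining part $u_L^\flat$ solves a finite-dimensional Hamiltonian system with Hamiltonian $\|u^\flat_L\|_\Sigma^2+gV_L$, where $V_L=\frac1\gamma\int|S_Lu_L|^{2\gamma}$. This system conserves the $L^2$ norm, so its flow is global.

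Therefore $K_L(t):=\|u_L^\flat(t)\|_\Sigma^2-\|u_L^\flat(0)\|_\Sigma^2$ is given by (2.2) with $V_L$ in place of $V$. Liouville's theorem gives
$$\mathbb E\big[f(u_L(t))e^{-K_L(t)}\big]=\int f\,d\mu .$$

On a compact time interval, $S_LF(S_Lu)\to F(u)$ uniformly in $L^{(p+1)/p}$. As long as $\|u_L-u\|_{p+1}\le1$, Duhamel's formula gives
$$\|(u_L-u)(t)\|_{p+1}\le o(1)+C\int_0^t(t-t')^{-1/2}\|(u_L-u)(t')\|_{p+1}\,dt'.$$
By Gronwall's lemma and continuity, $u_L\to u$ in $L^{p+1}$ locally uniformly in time. Hence $K_L\to K$, and Fatou's lemma yields
$$\mathbb E\big[f(u(t))e^{-K(t)}\big]\le\int f\,d\mu \tag{3.2}$$
for bounded continuous $f\ge0$ on $L^{p+1}$. This is an inequality between finite Borel measures, so it holds for all Borel $f\ge0$.

**Step 2: isoperimetry.** Let $d(u)=\min\{\|h\|_\Sigma:u-h\in\mathcal C\}\in[0,\infty]$. This function is lower semicontinuous, because $\mathcal C$ and the closed balls of $\Sigma$ are compact in $L^{p+1}$. By Borell's inequality, $\exp(d^2/(1+\epsilon))$ is $\mu$-integrable.

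Fix $0<\epsilon<\min(a,1)$; countably many values suffice. Put
$$\Lambda(t)=\frac{d(u(t))^2}{1+\epsilon}-K(t).$$
By (3.2) and Fubini's theorem, almost surely
$$\int_0^Te^{\Lambda(t)}\,dt<\infty. \tag{3.3}$$
Since $-K\le\Lambda$, (2.3) gives $(k+V)'\lesssim\tau^{a-1}\Lambda_+$. This is integrable by Hölder's inequality, as $a>0$ and $\Lambda_+\in L^m(0,T)$ for all finite $m$. Hence $k+V\le C$. It follows that
$$k\le C,\qquad V\le C+\Lambda_+/g,\qquad d(u(t))^2\lesssim g+\Lambda_+. \tag{3.4}$$

**Step 3: all times.** Let $t$ be close to $T$. By (3.3), the set where $\Lambda>\tau^{-\epsilon}$ has measure $O(\tau^\infty)$. So there is $t'\le t$ with $t-t'=O(\tau^\infty)$ and $\Lambda(t')\le\tau^{-\epsilon}$. Then $V(t')\lesssim1$, and $u(t')=z+h$ with $z\in\mathcal C$ and
$$\|h\|_\Sigma^2\le(1+\epsilon)(K(t')+\tau^{-\epsilon})\lesssim g(t).$$

Sobolev embedding gives $\|(e^{-irH}-1)h\|_{p+1}\lesssim|r|^{1/4}\|h\|_\Sigma$. Together with (G1) and Duhamel's formula, this gives, for $t''\in[t',t]$,
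$$\|u(t'')-u(t')\|_{p+1}\le O(\tau^\infty)\Big(1+\sup_{[t',t'']}\|u\|_{p+1}^p\Big).$$
By continuity the left side is $O(\tau^\infty)$ on all of $[t',t]$. Thus $V(t)\lesssim1$, and $K(t)-K(t')=O(\tau^\infty)$ by (2.2). This proves (3.1). ∎

**Lemma 5.** *In case (D), and almost surely in case (R),*
$$\Big|\int\zeta_X^2\big(|u(t)|^2-|U_0|^2\big)\Big|\le CX^{-1/4}\qquad\text{for all }X\text{ and all }t<T.$$

*Proof.* Equation (2.1) gives
$$\frac d{dt}\int\zeta_X^2|J_Nu|^2=2Q_{N,X}(u)+2\operatorname{Im}\int\zeta_X^2\,\overline{J_Nu}\;J_N\big(x^2u+gF(u)\big).$$
The last term tends to $0$ as $N\to\infty$, locally uniformly in $t$.

For almost every $t$ write $u=z+h$, with $z\in\mathcal C$ and $\|h\|_\Sigma=d(u)$ in case (R), and with $z=0$ in case (D). Expand $Q_{N,X}(z+h)$, and integrate by parts in the mixed term that contains $(J_Nz)'$. Hölder's inequality gives $\|\chi_Xf\|_2+\|\chi_X'f\|_2\lesssim X^{-1/2}\|f\|_{p+1}$. Since $u$ and $z$ are bounded in $L^{p+1}$, (G3) then gives
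$$|Q_{N,X}(u)|\lesssim X^{-1/4}(1+\|h\|_\Sigma).$$
Finally $\int_0^T\|h\|_\Sigma\,dt<\infty$, by (3.4) or the bound on $k$, because $a<2$. ∎

**Proof of Theorem 1(1).** The upper bound is the boundedness of $V$. Since $U_0\notin L^2$, Lemma 5 provides an $X$ with $\|\zeta_Xu(t)\|_2\ge1$ for all $t$. Hölder's inequality gives the lower bound. ∎

## 4. A regularised potential energy

From now on $1<p\le3$, so $1<\gamma\le2$ and $1\le a<2$. For $x,y\ge0$,
$$0\le(x+y)^\gamma-x^\gamma-y^\gamma\le\gamma xy^{\gamma-1}, \tag{4.1}$$
$$\frac{x^\gamma}\gamma+\frac{y^{\gamma'}}{\gamma'}-xy\gtrsim\big(x^{\gamma/2}-y^{\gamma'/2}\big)^2. \tag{4.2}$$
The first follows by differentiating in $x$. For the second, reduce to $y=1$ by homogeneity. Both sides then vanish only at $x=1$, to second order, and both grow like $x^\gamma$.

Let $\mathbb T$ be a circle of any length. Let $\rho\ge0$ be smooth on $\mathbb T$, let $0<\eta\le1$ and $\theta>0$, and put
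$$n=\rho+\eta,\qquad P(r)=r^\gamma/\gamma'.$$
There is a unique smooth pair $(\sigma,b)$ with $\sigma>0$ and
$$b_x=1-q,\qquad\theta\,P(\sigma)_x=nb,\qquad\text{where } q=n/\sigma. \tag{4.3}$$
Indeed, for $\Pi=P(\sigma)$ this system is the equation
$$-\theta(\Pi_x/n)_x+1-n/P^{-1}(\Pi)=0.$$
Its nonlinearity has positive derivative in $\Pi$, and the constants $P(\min n)$ and $P(\max n)$ are a subsolution and a supersolution. This gives existence, uniqueness and $\min n\le\sigma\le\max n$. The linearised operator is invertible, so the solution depends in a $C^1$ way on $(n,\theta)$.

Define
$$\phi=\sigma^{\gamma-1}+\frac{b^2}{2\theta},\qquad\phi_0=\phi-\eta^{\gamma-1},$$
$$D=\int\frac{nb^2}{2\theta},\qquad Y=\frac1\gamma\int n\sigma^{\gamma-1}+D,\qquad R=\frac1\gamma\int n^\gamma-Y,$$
$$\Gamma(n,\psi)=\int\Big(\frac{n^\gamma}\gamma+\frac{\psi^{\gamma'}}{\gamma'}-n\psi\Big).$$
Here $Y$ is the Moreau–Yosida regularisation of $\frac1\gamma\int n^\gamma$, and $x\mapsto x-b(x)$ is the optimal map. The proofs use only (4.3).

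**Lemma 6.**

(a) $\phi_x=b/\theta$ *and* $\eta^{\gamma-1}\le\phi\le(\max n)^{\gamma-1}$. *Also* $(q-1)_+\le\rho/\eta$ *and* $\int(1-q)_+=\int(q-1)_+$.

(b) $D\le R$, *and* $R+D\le\min\big\{\int(q-1)P(n),\ \int(n^\gamma-\eta^\gamma)\big\}$.

(c) $\Gamma(n,\phi)\le R$, $\ \int\phi_0^{\gamma'}\le\int(n^\gamma-\eta^\gamma)$, *and* $\|\phi_0\|_1+\theta^{-1/2}\|b\|_1\lesssim\|\rho\|_1/\eta$.

(d) $\int q_xn_x+\int qn_x^2/n\ge0$.

(e) *If $n$ and $\theta$ depend on $t$, then $Y'=\int\phi\,n_t-D\,\theta'/\theta$.*

*Proof.* (a) By (4.3), $\phi_x=P(\sigma)_x/\sigma+b(1-q)/\theta=b/\theta$. So $b=0$ at a maximum of $\phi$, which gives the upper bound. The rest follows from $\sigma\ge\eta$ and $\int(1-q)=0$.

(b) We have
$$2D=\int bP(\sigma)_x=\int(q-1)P(\sigma),\qquad R+D=\frac1\gamma\int\sigma^\gamma(q^\gamma-q).$$
Now use $(\gamma-1)(q-1)\le q^\gamma-q\le(\gamma-1)q^\gamma(q-1)$ and $n\sigma^{\gamma-1}\ge\eta^\gamma$.

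(c) Since $\phi_{xx}=(1-q)/\theta\le1/\theta$, Taylor's formula gives
$$\phi(x-b(x))\le\phi(x)-\frac{b(x)^2}{2\theta}=\sigma(x)^{\gamma-1}.$$
The map $x\mapsto x-b(x)$ is a diffeomorphism of $\mathbb T$ with Jacobian $q$. Hence
$$\int\phi^{\gamma'}\le\int q\sigma^\gamma=\int n\sigma^{\gamma-1}\le\int n^\gamma,$$
where the last step is $R+D\ge0$. As $\int n\phi=\int n\sigma^{\gamma-1}+D$ and $\phi_0^{\gamma'}\le\phi^{\gamma'}-\eta^\gamma$, the first two claims follow.

The same change of variables and concavity give
$$\int\phi_0\le\eta^{\gamma-2}\int q(\sigma-\eta)=\eta^{\gamma-2}\|\rho\|_1 .$$
Finally, Taylor's formula with step $\sqrt\theta$ gives
$$\theta^{-1/2}\|b\|_1=\sqrt\theta\|\phi_x\|_1\le2\|\phi_0\|_1+\tfrac12\|1-q\|_1,$$
and $\|1-q\|_1\le2\|\rho\|_1/\eta$ by (a).

(d) Let $l_n,l_q,l_\sigma$ be the logarithmic derivatives of $n,q,\sigma$, so that $l_n=l_q+l_\sigma$. Put $\Xi=\sigma^{2-\gamma}b/((\gamma-1)\theta)$. Then (4.3) gives $nl_\sigma=q^2\Xi$ and
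$$\Xi_x=(2-\gamma)\frac{nl_\sigma^2}{q^2}+\frac{(1-q)\sigma^{2-\gamma}}{(\gamma-1)\theta}.$$
Since $(q^3-1)(q-1)\ge0$ and $0\le2-\gamma\le1$,
$$\int q_xn_x=\int nq\,l_q^2-\frac13\int(q^3-1)\Xi_x\ge\int nq\Big(l_q^2-\frac13l_\sigma^2\Big).$$
Add $\int nq\,l_n^2$ and use $l_\sigma^2\le2(l_n^2+l_q^2)$.

(e) Differentiate $Y$ and substitute
$$\frac1\theta\int nbb_t=\int P(\sigma)q_t=\frac1{\gamma'}\int\big(\sigma^{\gamma-1}n_t-n\sigma^{\gamma-2}\sigma_t\big).$$
The terms containing $\sigma_t$ cancel. ∎

## 5. The virial inequality and the Lyapunov functional

### Set-up

For $\delta,\omega>0$ put
$$c_0=\omega+\frac{4\delta(1-\delta)}\omega,\qquad c_1=\omega+\frac{4\delta(a-1-\delta)}\omega.$$
Call $(\delta,\omega)$ *admissible* if $2\delta<\omega$, $3\delta<a$, and
$$c_0^2<4(a-\delta)(2-a+\delta),\qquad c_1^2<4(a-3\delta)(2-a+\delta). \tag{5.1}$$
For every $a\in[1,2)$, the pair $(\delta,\sqrt\delta)$ is admissible when $\delta$ is small. Moreover,
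$$(\tfrac14,1)\text{ is admissible for }1\le a\le\tfrac98,\qquad(\tfrac13,1)\text{ is admissible for }\tfrac98\le a\le\tfrac76. \tag{5.2}$$
By convexity in $a$, (5.2) follows by substituting the endpoints into (5.1). Fix an admissible pair and set
$$\theta(t)=8g\tau^2/\omega^2\sim\tau^{\gamma-1}.$$

We work on an interval $I=\{t:\tau_*\le\tau\le\tau_0\}$, with parameters $N$ and $\eta$ independent of $t$. Put
$$v=J_Nu,\qquad w=\zeta_Nv,\qquad\rho=|w|^2,\qquad j=2\operatorname{Im}(\bar ww_x).$$
The function $w$ is smooth in $x$ and $C^1$ in $t$. It solves
$$iw_t+w_{xx}=x^2w+g|v|^{p-1}w+Z, \tag{5.3}$$
where
$$Z=g\zeta_N\big(J_NF(u)-F(v)\big)+\zeta_N[J_N,x^2]u+2\zeta_N'v_x+\zeta_N''v.$$
Consequently
$$\rho_t+j_x=f:=2\operatorname{Im}(\bar wZ),$$
$$j_t=\big(\rho_{xx}-4|w_x|^2-2\operatorname{Re}(\bar wZ)\big)_x-2g\zeta_N^2P(|v|^2)_x-4x\rho+4\operatorname{Re}(\bar Zw_x). \tag{5.4}$$
All terms are supported in $[-2N,2N]$. We regard them as functions on $\mathbb T=\mathbb R/8N\mathbb Z$ and apply Section 4 at each time.

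Let
$$m_0=1+\sup_I\|w\|_2^2,\qquad A=1+\sup_I\|w\|_\infty,$$
and assume
$$m_0\,\eta^{1/\gamma'}\le\tfrac12. \tag{5.5}$$
By (4.1), $\int(n^\gamma-\eta^\gamma)=\int\rho^\gamma+O(m_0\eta^{\gamma-1})\lesssim1$. Lemma 6 then gives $R+D+\|\phi_0\|_{\gamma'}\lesssim1$.

In case (R), $\|w_x\|_2$ is too large to be useful. We use instead the weaker norm
$$\|\psi\|_*^2=\sup\Big\{\int\chi|\psi|^2:\ 0\le\chi\le1,\ \int\chi\le2m_0/\eta\Big\}.$$
It satisfies $\|\psi\|_*\le\min\{\|\psi\|_2,(2m_0/\eta)^{1/2}\|\psi\|_\infty\}$. Put $\tilde k=\|w_x\|_*^2/g$.

For a small $\epsilon_0>0$ to be fixed below, collect all errors in
$$\begin{aligned}\mathcal E={}&\big(\tilde k-(1+\epsilon_0)k\big)_++\|u-v\|_{p+1}+\|u-w\|_{p+1}+m_0\eta^{1/\gamma'}\\&+\sqrt\theta\Big(\frac{\|xw\|_2}g+\frac{A^{\gamma-1}}N\Big)+\Big(\tau A^{\gamma-1}(1+\tilde k^{1/2})+\frac{A^{3-\gamma}}{\eta g}\Big)\|Z\|_* .\end{aligned} \tag{5.6}$$
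The norms involving $u$ are taken on $\mathbb R$. Constants in this section do not depend on $N$, $\eta$ or $I$.

We record two consequences. The first is
$$\frac1\gamma\int(n^\gamma-\eta^\gamma)=V+O(\mathcal E). \tag{5.7}$$
For the second, note that $\phi_0\le A^{2\gamma-2}$ and $\|\phi_0\|_1\lesssim m_0/\eta$. So for any $t,t_1\in I$,
$$\tau\int\phi_0(t_1)|f(t)|\le2\tau\Big(\int\phi_0(t_1)\rho(t)\Big)^{1/2}\Big(\int\phi_0(t_1)|Z(t)|^2\Big)^{1/2}\lesssim\tau A^{\gamma-1}\|Z\|_*\le\mathcal E(t). \tag{5.8}$$

### The virial inequality

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the real space $L^2(n\,dx)$. Put
$$\nu=j/n,\qquad r=\theta'/\theta,\qquad M=\int bj=\langle b,\nu\rangle.$$
The weight $\rho/n$ is allowed in the definition of $\|\cdot\|_*$. Hence
$$\|\nu\|^2\le4g\tilde k,\qquad\int f^2/n\le4\|Z\|_*^2.$$

**Lemma 7.** *At each time there is a self-adjoint operator $0\le\mathsf B\le1$ on $L^2(n\,dx)$ such that*
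$$M'\le rM+\langle\mathsf B(\nu-rb),\nu\rangle+4g\tilde k-\|\nu\|^2-2g(R+D)+Cg\mathcal E.$$

*Proof.* **The term $\int b_tj$.** Put $b^\circ=b_t+\nu b_x-rb$, $\ \Pi^\circ=\Pi_t+\nu\Pi_x$ and $c_\sigma=n/(\sigma^2P'(\sigma))$. Differentiate (4.3) and use $n_t+(n\nu)_x=f$. This gives
$$\big(b^\circ-(\nu-rb)\big)_x=c_\sigma\Pi^\circ-f/\sigma,\qquad\theta\,\Pi^\circ_x=nb^\circ+fb. \tag{5.9}$$
The operator $\mathsf A=-\frac\theta n\partial_xc_\sigma^{-1}\partial_x$ is self-adjoint and nonnegative on $L^2(n\,dx)$. Let $\mathsf B=\mathsf A(1+\mathsf A)^{-1}$.

With $f$ replaced by $0$, the linear system (5.9) has a solution with first component $\mathsf B(\nu-rb)$. Hence $b^\circ=\mathsf B(\nu-rb)+b^\sharp$, where
$$b^\sharp_x=c_\sigma\Pi^\sharp-f/\sigma,\qquad\theta\,\Pi^\sharp_x=nb^\sharp+fb.$$
The identity $\int(b^\sharp\Pi^\sharp)_x=0$ reads
$$\int n(b^\sharp)^2+\theta c_\sigma(\Pi^\sharp)^2=\int f\big(\theta\,\Pi^\sharp/\sigma-bb^\sharp\big).$$
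By Cauchy–Schwarz and Lemma 6(a),
$$\|b^\sharp\|^2\le\int\frac{f^2}n\big(b^2+\theta P'(\sigma)\big)\le2\theta\int\frac{f^2}n\phi\lesssim\theta A^{2\gamma-2}\|Z\|_*^2.$$
Since $\sqrt\theta\sim\tau\sqrt g$, this gives $|\langle b^\sharp,\nu\rangle|\lesssim g\mathcal E$. Therefore
$$\int b_tj=rM+\langle\mathsf B(\nu-rb),\nu\rangle-\int(1-q)n\nu^2+O(g\mathcal E). \tag{5.10}$$

We now insert (5.4) into $\int bj_t$ and integrate by parts, using $b_x=1-q$.

**Kinetic terms.** Since $4\rho|w_x|^2=j^2+\rho_x^2$, we have
$$4|w_x|^2=n\nu^2+\frac{n_x^2}n+\frac{4\eta}n|w_x|^2.$$
By Lemma 6(d),
$$\int(1-q)\big(4|w_x|^2-n_{xx}\big)\le\int(1-q)n\nu^2+4\int\Big(\frac\rho n+(1-q)_+\frac\eta n\Big)|w_x|^2-\|\nu\|^2.$$
By Lemma 6(a), the weight in the second integral is allowed in $\|\cdot\|_*$, so that term is at most $4g\tilde k$. The first integral cancels the one in (5.10).

**Pressure terms.** These are
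$$2g\int(1-q)\zeta_N^2P(|v|^2)+2g\int b\,(\zeta_N^2)'P(|v|^2).$$
The second is $O(g\mathcal E)$, because $|b|\le\sqrt{2\theta}A^{\gamma-1}$. The function $\zeta_N^2P(|v|^2)-P(\rho)$ is nonnegative and has integral $O(\|v-w\|_{p+1})$. As $1-q\le1$, it remains to bound $\int(1-q)P(\rho)$ from above.

Put
$$S=\int(q-1)P(n),\qquad E=P(n)-P(\rho)-P(\eta),\qquad\lambda=\eta^{1/\gamma'}\le\tfrac12.$$
By (4.1), $0\le E\le(\gamma-1)\eta\rho^{\gamma-1}$. Where $\rho\le\eta^{1/\gamma}$, we get $(q-1)_+E\le\rho^\gamma\le\lambda\rho$. Elsewhere $E\le2\lambda(P(n)-P(\eta))$. Also $\int q(P(n)-P(\eta))=S+O(1)$. By Lemma 6(b) and $R+D\lesssim1$,
$$\int(1-q)P(\rho)=-S+\int(q-1)E\le-(1-2\lambda)S+C\lambda m_0\le-(R+D)+C\mathcal E.$$

**Remaining terms.** First, $\int|bx|\rho\le\sqrt{2\theta D}\,\|xw\|_2$.

Next, the bounds on $\|b\|_\infty$ and $\|b\|_1$ give
$$\int|bZw_x|\lesssim\sqrt\theta A^{\gamma-1}\|Z\|_*\|w_x\|_*.$$

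Finally, $|1-q|\le(1-q)_++\rho/\eta$. Using the allowed weights $(1-q)_+$ and $\min(1,\rho)$,
$$\int|1-q||wZ|\le\Big(m_0^{1/2}+\eta^{-1}\Big(\int\rho^2+\rho^3\Big)^{1/2}\Big)\|Z\|_*\lesssim\eta^{-1}A^{3-\gamma}\|Z\|_*.$$
All three are $O(g\mathcal E)$. ∎

### The Lyapunov functional

**Proposition 8.** *If $\epsilon_0$ and $\tau_0$ are small enough, depending only on $a,\delta,\omega$, then on $I$*
$$|k|+\tilde k+R\lesssim\Big(\frac\tau{\tau_0}\Big)^\delta\big(1+\mathcal E(T-\tau_0)\big)+\mathcal E(t)+\int_\tau^{\tau_0}\Big(\frac\tau{\tau'}\Big)^\delta\mathcal E(T-\tau')\frac{d\tau'}{\tau'}.$$

*Proof.* Put $\mathbf b=b/\sqrt{2\theta}$ and $\mathbf y=\nu/(2\sqrt g)$, so that $\|\mathbf b\|^2=D$ and $\|\mathbf y\|^2\le\tilde k$. Define
$$m=\frac{\tau M}\theta=\omega\langle\mathbf b,\mathbf y\rangle,\qquad\tilde Y=Y-\frac{\eta^\gamma|\mathbb T|}\gamma-\eta^{\gamma-1}\int\rho,$$
$$\mathcal L=k+V-\tilde Y+\frac{4\delta}{\omega^2}\,m.$$

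By (5.7), $V-\tilde Y=R+O(\mathcal E)$. Also $k\ge(\tilde k-\mathcal E)/(1+\epsilon_0)$, and $D\le R$ gives $4\delta\omega^{-2}|m|\le\frac{2\delta}\omega(\tilde k+R)$. Since $2\delta<\omega$ and $k,R\le C$, for small $\epsilon_0$ we obtain
$$|k|+\tilde k+R\lesssim\mathcal L+C\mathcal E\lesssim1+\mathcal E. \tag{5.11}$$

Let $a_t=\tau g'/g=a+O(\tau^2)$, so that $\tau r=a_t-2$. By (2.3), Lemma 6(e), (5.8) and Lemma 7,
$$\tau(k+V)'=-a_tk,\qquad\tau\tilde Y'=m+(2-a_t)D+O(\mathcal E),$$
$$\tau m'\le-m+(2-a_t)\omega\langle\mathsf B\mathbf b,\mathbf y\rangle+\frac{\omega^2}2\big(\langle\mathsf B\mathbf y,\mathbf y\rangle+\tilde k-\|\mathbf y\|^2\big)-\frac{\omega^2}4(R+D)+C\mathcal E.$$

In $\tau\mathcal L'+\delta\mathcal L$ the terms containing $R$ cancel. Put $\mathbf y_0=(1-\mathsf B)^{1/2}\mathbf y$ and $\mathbf y_1=\mathsf B^{1/2}\mathbf y$, and define $\mathbf b_0,\mathbf b_1$ likewise. Use the lower bound for $k$, and then replace $a_t$ by $a$. The result is
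$$\begin{aligned}\tau\mathcal L'+\delta\mathcal L\le{}&-\sum_{l=0,1}\Big[(a-\delta-2l\delta)\|\mathbf y_l\|^2+c_l\langle\mathbf b_l,\mathbf y_l\rangle+(2-a+\delta)\|\mathbf b_l\|^2\Big]\\&-(a-3\delta)\big(\tilde k-\|\mathbf y\|^2\big)+C(\epsilon_0+\tau_0^2)(\tilde k+D)+C\mathcal E.\end{aligned}$$
By (5.1) both quadratic forms are positive definite. So the sum and the term after it are together at most $-c(\tilde k+D)$.

For small $\epsilon_0$ and $\tau_0$ it follows that $(\tau^{-\delta}\mathcal L)'\le C\tau^{-\delta-1}\mathcal E$. Integrate and use (5.11). ∎

## 6. Choice of the parameters

**Proposition 9.** *There is $\kappa\in(0,1)$, depending only on $p$ and on the case, with the following property. For all small $\tau_*$ one can choose $\tau_0,N,\eta$ so that (5.5) holds, $A\le\tau_*^{-1/2}$, and*
$$|k|+\tilde k+R+\mathcal E\lesssim\tau_*^\kappa\qquad\text{on }I_*=\{t:\tau_*\le\tau\le2\tau_*\}.$$
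*Here $N\to\infty$ and $\eta\to0$ as $\tau_*\to0$. One can take $\kappa>3-p$ if $p>8/3$ in case (D), or if $p\ge2.99$ in case (R).*

We use the Gagliardo–Nirenberg inequality
$$\|h\|_\infty^{p+3}\lesssim\|h\|_{p+1}^{p+1}\|h'\|_2^2. \tag{6.1}$$

*Proof in case (D).* Fix $\tau_0$ as in Proposition 8 and take $\eta=\tau_*^{\gamma'}$. By (6.1), $A\lesssim\tau_*^{-a/(p+3)}$, and $a/(p+3)<\frac12$.

The set $u(I)$ is compact in $\Sigma$. So as $N\to\infty$ we have $v,w\to u$ in $\Sigma$ and $Z\to0$ in $L^2$, uniformly on $I$. For $N$ large, depending on $\tau_*$, this gives
$$\mathcal E\lesssim\tau_*+\sqrt{\theta/g}\lesssim\tau.$$
Proposition 8 gives the claim with $\kappa=\delta$. Since $3-p=2(a-1)$, (5.2) allows $\delta>3-p$ whenever $a<7/6$, that is, $p>8/3$. ∎

*Proof in case (R).* For $0<\xi\le\frac1{20}$ choose
$$\tau_0=\tau_*^{1-\xi},\qquad\eta=\tau_*^{\xi/2},\qquad N\sim\eta\,\tau_0^{-a},$$
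and put
$$g_*=\tau_*^{-a},\qquad A_*=g_*^{1/(p+3)},\qquad\ell=g_*/N\sim\tau_*^{-(a+1/2)\xi}.$$
On $I$ we have $g_*^{1/2}\lesssim N/\eta\lesssim g\lesssim g_*$. Write $X_1\lessapprox X_2$ if $X_1\le C_\epsilon\tau_*^{-\epsilon}X_2$ for every $\epsilon>0$.

Apply (3.1) with $\epsilon$ arbitrarily small. Then $\|h\|_\Sigma^2\lesssim g$ and $\|h\|_{p+1}\lesssim1$. The maps $u\mapsto w\in H^1$ and $u\mapsto Z\in L^2$ are Lipschitz on bounded subsets of $L^{p+1}$, with constants polynomial in $N$ and $g$. The remainder in (3.1) therefore changes $w$ and $Z$ by $O(\tau_*^\infty)$ in these norms. It changes $u-v$ and $u-w$ by $O(\tau_*^\infty)$ in $L^{p+1}$. We may thus compute with $u=z+h$.

**Size and kinetic energy.** Lemma 5 and (G2) for $U_0$ give $\|u\|_{L^2(|x|\le4N)}\lessapprox1$. Hence $m_0\lessapprox1$, $\|xw\|_2\lessapprox N$, and (5.5) holds. By (6.1) and (G2),
$$A+\|z+h\|_{L^\infty(|x|\le4N)}\lessapprox A_*.$$
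By (G2), $|(J_Nz)'|\lessapprox N^{1/2}$ on $[-2N,2N]$. Therefore $\|w_x\|_*-\|h\|_\Sigma\lessapprox(N/\eta)^{1/2}$. Together with (3.1) this gives
$$\big(\tilde k-(1+\epsilon_0)k\big)_+\lessapprox\frac N{\eta g}\sim\Big(\frac\tau{\tau_0}\Big)^a,\qquad\tilde k\lessapprox1.$$

**Increments.** Let $\Delta_yu=u(\cdot-y)-u$, with $|y|\le2/N$. Then
$$\|\Delta_yh\|_\infty^2\lesssim\ell,\qquad\|\Delta_yh\|_2^2\lesssim\frac\ell N=\frac{\ell^2}{g_*},\qquad\sup_{|x|\le3N}|\Delta_yz|^2\lessapprox\frac1N.$$
The first two bounds also hold for $h1_{|x|\ge N/2}$ in place of $\Delta_yh$. With the tail bound in (G2), they give
$$\|u-v\|_{p+1}+\|u-w\|_{p+1}\lessapprox\big(\ell^\gamma N^{1-\gamma}\big)^{\frac1{2\gamma}}\le\ell\,g_*^{-1/(2\gamma')}.$$
Since $(N\eta)^{-1}\lesssim\ell^2/g_*$, they also give
$$\sup_{|x|\le3N}|\Delta_yu|\lessapprox\ell^{1/2},\qquad\|1_{|x|\le2N}\Delta_yu\|_*\lessapprox\ell\,g_*^{-1/2}. \tag{6.2}$$

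**The forcing term.** We use the commutator cancellation of Constantin, E and Titi [CET]. For $z_1,z_2\in\mathbb C$,
$$|F(z_2)-F(z_1)-dF(z_1)(z_2-z_1)|\lesssim(|z_1|+|z_2|)^{(p-2)_+}|z_2-z_1|^{\min(p,2)}.$$
Take $z_1=v(x)$ and $z_2=u(x-y)$, and average in $y$ against the kernel of $J_N$. The linear term averages to zero. So for $|x|\le2N$,
$$|J_NF(u)-F(v)|\lessapprox A_*^{(p-2)_+}\ell^{1/2}\int N\varphi(Ny)|\Delta_yu|\,dy.$$
The other three terms of $Z$ have $L^2$ norm $\lesssim\|u\|_{L^2(|x|\le4N)}\lessapprox1$. For $[J_N,x^2]$ this uses $|(x-y)^2-x^2|\lesssim1$ when $|x|\le2N$ and $|y|\le1/N$. By (6.2),
$$\|Z\|_*\lessapprox g\,g_*^{-1/2}A_*^{(p-2)_+}\ell^{3/2}.$$

**Conclusion.** We have $\tau\sqrt g\sim\sqrt\theta\lesssim\eta^{-1}\tau_*^{(\gamma-1)/2}$ and $g_*^{1/2}=A_*^{\gamma+1}$. The second line of (5.6) is therefore
$$\lessapprox\eta^{-1}\ell^{3/2}\Big(\tau_*^{(\gamma-1)/2}A_*^{\gamma-1+(p-2)_+}+A_*^{-\min(p-1,1)}\Big).$$
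Altogether,
$$\mathcal E\lessapprox(\tau/\tau_0)^a+\tau_*^{\xi/(2\gamma')}+\tau_*^{\,e(p)-(\frac{3a}2+\frac54)\xi},$$
where
$$e(p)=\min\Big\{\frac{(p-1)^2-(5-p)(p-2)_+}{2(p+3)},\ \frac{(5-p)\min(p-1,1)}{2(p+3)},\ \frac{(5-p)(p-1)}{4(p+1)}\Big\}.$$
This is positive on $(1,3]$. Indeed, for $p\ge2$ the first numerator is $2p^2-9p+11$, which has no real root.

Since $\delta<a$, Proposition 8 gives the claim for every
$$\kappa<\min\Big\{\delta\xi,\ \frac\xi{2\gamma'},\ e(p)-\Big(\frac{3a}2+\frac54\Big)\xi\Big\}.$$
The minimum is positive when $\xi$ is small.

For $2.99\le p\le3$ take $\delta=\frac14$ and $\xi=\frac1{20}$. Then $e(p)>0.16$, $\ \frac{3a}2+\frac54<2.76$ and $1/\gamma'>0.498$. So $\kappa=0.012$ is allowed, and it exceeds $3-p$. ∎

## 7. Proof of Theorems 1 and 2

Fix a small $\tau_*$, take the parameters of Proposition 9, and put $\Delta=\tau_*^\kappa$. Let $t_1$ be the left endpoint of $I_*$. A subscript $1$ denotes the value at $t_1$. Let $\psi=\phi(t_1)$. By Lemma 6,
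$$\theta_1\psi_x^2\le2\psi\le2A^{2\gamma-2},\qquad\theta_1\int n_1\psi_x^2=2D_1\lesssim\Delta. \tag{7.1}$$

### Step 1. The density hardly changes on $I_*$

Let $\Gamma(t)=\Gamma(n(t),\psi)$ and $\Gamma_*=\sup_{I_*}\Gamma$. We show that $\Gamma_*\lesssim\Delta$.

By Lemma 6(c), $\Gamma(t_1)\lesssim\Delta$. By (2.3) and $|k|\lesssim\Delta$, we have $V(t)-V(t_1)=O(\Delta)$. Hence (5.7), the mass equation and (5.8) give
$$\Gamma(t)=O(\Delta)-\int\phi_0(t_1)(\rho-\rho_1)=O(\Delta)-\int_{t_1}^t\!\!\int\psi_xj.$$
By Cauchy–Schwarz and $\|\nu\|^2\lesssim g\Delta$,
$$\tau\Big|\int\psi_xj\Big|\lesssim\Delta^{1/2}\Big(\theta_1\int n\psi_x^2\Big)^{1/2}.$$
By (7.1), the set $\{n\le4n_1\}$ contributes $O(\Delta)$ to $\theta_1\int n\psi_x^2$. On its complement $n^{\gamma/2}\le2(n^{\gamma/2}-n_1^{\gamma/2})$, so
$$\theta_1n\psi_x^2\le2n\psi\lesssim n^\gamma+\psi^{\gamma'}\lesssim\big(n^{\gamma/2}-\psi^{\gamma'/2}\big)^2+\big(n_1^{\gamma/2}-\psi^{\gamma'/2}\big)^2.$$
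By (4.2) the integral of the right side is $O(\Gamma_*)$. Thus $\Gamma_*\lesssim\Delta+\Delta^{1/2}(\Delta+\Gamma_*)^{1/2}$, and so $\Gamma_*\lesssim\Delta$.

### Step 2. The amplitude

Let $\Psi=\psi^{\gamma'/2}-\eta^{\gamma/2}$ on $[-4N,4N]$, and $\Psi=0$ elsewhere. We have
$$\big(\rho^{\gamma/2}+\eta^{\gamma/2}-n^{\gamma/2}\big)^2\le\min(\rho,\eta)^\gamma\le\eta^{\gamma-1}\rho.$$
So Step 1 and (4.2) give $\||w|^\gamma-\Psi\|_2\lesssim\Delta^{1/2}$ on $I_*$. The same bound holds for $u$ and $v$, which differ from $w$ by $O(\Delta)$ in $L^{2\gamma}$.

Since $\Psi$ does not depend on $t\in I_*$, we can sum over dyadic values of $\tau_*$. We obtain $\alpha\ge0$ such that
$$\big\||u(t)|^\gamma-\alpha^\gamma\big\|_2\lesssim\tau^{\kappa/2}. \tag{7.2}$$
In particular $|u(t)|\to\alpha$ in $L^{p+1}$.

Lemma 5 now gives
$$\int\zeta_X^2\alpha^2=\int\zeta_X^2|U_0|^2+O(X^{-1/4}).$$
In case (R) this shows that $\alpha\notin L^2$. In case (D) it shows that $\|\alpha\|_2=\|U_0\|_2$, so the convergence also holds in $L^2$.

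Undoing the lens transform,
$$\mathcal U(s,x)=\varsigma^{1/2}e^{-isx^2/(1+4s^2)}\,u(t,\varsigma x),\qquad\varsigma=\sin2t=1-O(\tau^2),\qquad\tau\sim s^{-1}. \tag{7.3}$$
Dilations are strongly continuous, so (7.2) and (7.3) prove Theorem 1(2) and the first assertion of Theorem 2.

### Step 3. The phase

Assume now that $\kappa>3-p$. Fix $0\le\chi\in C_c^\infty(\mathbb R)$ and a bounded interval $\Omega$ containing its support. For small $\tau_*$ the weight $1_\Omega$ is allowed in $\|\cdot\|_*$. Hence on $I_*$,
$$\|w_x\|_{L^2(\Omega)}\lesssim(g\Delta)^{1/2},\qquad\|Z\|_{L^2(\Omega)}\lesssim g\Delta.$$

The functions $|w|^\gamma$, $|w_1|^\gamma$, $|v|^\gamma$, $\alpha^\gamma$ and $\psi^{\gamma'/2}$ are bounded in $L^2(\Omega)$. By Step 2 they differ from one another by $O(\Delta^{1/2})$ in that space. Since $2/\gamma'\le1$, for $x_0,x_1,x_2\ge0$ we have
$$x_0^{2/\gamma}\big|x_1^{2/\gamma'}-x_2^{2/\gamma'}\big|\le x_0\big(|x_1-x_0|+|x_2-x_0|\big).$$
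As $2\gamma/\gamma'=p-1$, it follows that
$$\int_\Omega\big(|w|^2+|w_1|^2+\alpha^2\big)\Big(\big|\psi-|v|^{p-1}\big|+\big|\psi-\alpha^{p-1}\big|\Big)\lesssim\Delta^{1/2}. \tag{7.4}$$

Let
$$G(t)=\int_0^tg,\qquad\Theta=G(t)-G(t_1)=O(g\tau),\qquad W=w-e^{-i\Theta\psi}w_1.$$
Then $W(t_1)=0$, and by (5.3)
$$W_t+ig\psi W=i\Big(w_{xx}-x^2w+g\big(\psi-|v|^{p-1}\big)w-Z\Big).$$
By (7.1), $\Theta\|\psi_xw_1\|_2\lesssim(g\Delta)^{1/2}$. As $g\Delta\gtrsim1$, we get $\|W\|_{H^1(\Omega)}\lesssim(g\Delta)^{1/2}$.

Multiply the equation by $\chi\overline W$, take real parts, integrate by parts in the term $w_{xx}$, and use (7.4). This gives $\frac d{dt}\int\chi|W|^2\lesssim g\Delta^{1/2}$. Hence
$$\int\chi|W|^2\lesssim g\tau\Delta^{1/2}\sim\tau_*^{(\kappa-(3-p))/2}.$$

By (7.4) and $|e^{ix}-e^{iy}|^2\le2|x-y|$, we may replace $\psi$ by $\alpha^{p-1}$ at the same cost. We may also replace $w$ by $u$. Thus for $t\in I_*$,
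$$\int\chi\,\Big|e^{iG(t)\alpha^{p-1}}u(t)-e^{iG(t_1)\alpha^{p-1}}u(t_1)\Big|^2\lesssim\tau_*^{(\kappa-(3-p))/2}.$$
The exponent is positive. Summing the square roots over dyadic $\tau_*$ shows that $e^{iG\alpha^{p-1}}u$ converges in $L^2_{\rm loc}$ to some $u_+$. By Step 2, $|u_+|=\alpha$.

### Step 4. Return to the original variables

For each $t$ close to $T$, use the function $\psi$ associated with $\tau_*=\tau$. Since $G\lesssim\tau^{1-a}\log(1/\tau)$, (7.4) gives
$$\big(e^{iG(\psi-\alpha^{p-1})}-1\big)u_+\to0\quad\text{in }L^2_{\rm loc}. \tag{7.5}$$
Hence $e^{iG\psi}u\to u_+$ in $L^2_{\rm loc}$.

By (7.1) and $A\le\tau^{-1/2}$, on bounded sets
$$G\,|\psi(\varsigma x)-\psi(x)|\lesssim G\tau^2\theta^{-1/2}A^{\gamma-1}\lesssim\tau^{(3-a)/2}\log(1/\tau)\to0.$$
So (7.3) gives $e^{iG\psi}\mathcal U\to u_+$ in $L^2_{\rm loc}$. By (7.5), also $e^{iG\alpha^{p-1}}\mathcal U\to u_+$ in $L^2_{\rm loc}$.

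The moduli converge in $L^{p+1}$, and in case (D) also in $L^2$. By Vitali's theorem, $e^{iG\alpha^{p-1}}\mathcal U\to u_+$ in the same spaces.

Finally,
$$G=\int_0^s(1+4r^2)^{-\frac{p-1}4}\,dr=\Phi(s)+C_p+o(1)$$
for a real constant $C_p$. Put $\beta=e^{-iC_p\alpha^{p-1}}u_+$ and use dominated convergence. With the ranges in Proposition 9, this proves Theorem 1(3) and the second assertion of Theorem 2. ∎
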